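\documentclass[a4paper,USenglish,cleveref]{lipics-v2021}
\usepackage{amsmath,amssymb}

\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\col}[1]{\ensuremath{#1}-\textsc{Coloring}}
\newcommand{\sat}{3-\textsc{Sat}}
\newcommand{\hT}{\widehat{T}}
\DeclareMathOperator{\len}{len}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{No dichotomy for $H$-coloring of diameter-2 graphs}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\nolinenumbers
\hideLIPIcs

\begin{document}
\maketitle

\begin{abstract}
We study the \col{H} problem in graphs of diameter 2.
In general graphs, by the theorem of Hell and Ne\v{s}et\v{r}il, it is polynomial-time solvable or \NP-complete for every fixed graph $H$.

We show that, under the Exponential Time Hypothesis (ETH), there is no such dichotomy for diameter-2 graphs.
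For every integer $c \geq 4$ we construct a graph $H$ for which the problem can be solved in time $2^{\Oh((\log n/\log\log n)^c)}$, and this is optimal under the ETH.
Thus these problems contain an infinite hierarchy of \NP-intermediate ones.
Every running time $2^{\Theta(n^{1/c})}$ with integer $c \geq 2$ occurs as well.
Furthermore, unless all of \NP\ can be solved in quasi-polynomial time, it is undecidable whether a given graph $H$ yields an \NP-hard problem.

As one ingredient, we show how to count the 3-colorings of a diameter-2 graph, and to find one of minimum cost, in quasi-polynomial time.
\end{abstract}

\section{Introduction}

A standard response to the \NP-hardness of a graph problem is to restrict its instances and to ask where the border of tractability moves.
For coloring problems this question is best phrased in terms of homomorphisms.
For a fixed graph $H$, called the \emph{target}, the \col{H} problem asks whether a given graph $G$ has an edge-preserving map to $H$.
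The case $H=K_k$ is \col{k}.
For unrestricted instances the border is known exactly.

\begin{theorem}[Hell, Ne\v{s}et\v{r}il~\cite{HN}]\label{thm:HN}
For a simple graph $H$, the \col{H} problem is polynomial-time solvable if $H$ is bipartite, and \NP-complete otherwise.
\end{theorem}

If $\mathsf{P}\neq\NP$, then some problems in \NP\ are \emph{\NP-intermediate}, i.e., neither polynomial-time solvable nor \NP-hard~\cite{Ladner}.
\cref{thm:HN} says that no \col{H} problem is among them.
The same is true for list homomorphisms~\cite{FHH} and for all finite-domain constraint satisfaction problems~\cite{Bulatov,Zhuk}.

We consider instances of diameter at most 2.
This restriction looks mild, as it can be met by adding one universal vertex.
In particular, \col{k} remains \NP-complete for $k\geq 4$.
For other targets, however, it changes the picture.
Mertzios and Spirakis~\cite{MS} solved \col{3} in $n$-vertex diameter-2 graphs in time $2^{\Oh(\sqrt{n\log n})}$.
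D\k{e}bski, Piecyk, and Rz\k{a}\.zewski~\cite{DPR} improved this to $2^{\Oh(n^{1/3}\log^2 n)}$.
Polynomial-time algorithms have been given when certain short cycles are excluded~\cite{KS,MPS,Murakami}, and Groenland, Koerts, and Spirkl~\cite{GKS} asked for a quasi-polynomial algorithm in general.

The paper~\cite{DPR} closes with two further directions: other targets, and weighted colorings.
It treats the targets of maximum degree 2.
Later Piecyk covered a much larger family.

\begin{theorem}[Piecyk~\cite{Piecyk}]\label{thm:piecyk}
If $H$ is triangle-free, then \col{H} in diameter-2 graphs is polynomial-time solvable, even with lists.
\end{theorem}

These results point to a general question: what is the analogue of \cref{thm:HN} for diameter-2 graphs?
One might expect that $K_3$ is the main obstacle, and that running times such as $2^{n^{1/3}}$ only reflect the limits of current methods.

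\subparagraph*{Our results.}
We show that, under standard assumptions, there is no such analogue.
The following theorem is our main result.

\begin{theorem}\label{thm:main}
Let $f(n)=(\log n/\log\log n)^c$ for an integer $c\geq 4$, or $f(n)=n^{1/c}$ for an integer $c\geq 2$.
There is a graph $H$ such that \col{H} in $n$-vertex diameter-2 graphs can be solved in time $2^{\Oh(f(n))}$, but not in time $2^{o(f(n))}$, unless the ETH fails.
\end{theorem}

Under the ETH, the first family consists of \NP-intermediate problems, no two of which are polynomial-time equivalent.
A weaker hypothesis suffices to rule out a dichotomy.

\begin{corollary}\label{cor:intermediate}
Suppose that for some $\varepsilon>0$, \sat\ with $m$ clauses cannot be solved in time $2^{\Oh(m^\varepsilon)}$.
Then there is a graph $H$ for which \col{H} in diameter-2 graphs is \NP-intermediate.
\end{corollary}

One could still hope for a criterion that recognizes the \NP-hard cases.
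Our second theorem shows that there is no effective one.

\begin{theorem}\label{thm:undecidable}
Given a Minsky machine $Z$, one can construct a graph $H$ such that \col{H} in diameter-2 graphs is \NP-complete if $Z$ halts, and solvable in quasi-polynomial time otherwise.
Hence, unless every problem in \NP\ can be solved in quasi-polynomial time, the set of graphs $H$ for which the problem is \NP-hard is undecidable.
\end{theorem}

All our targets are simple, $K_4$-free, and 4-colorable.
This is as low as one can go without reaching known cases: triangle-free targets fall under \cref{thm:piecyk}, and a 3-colorable target with a triangle defines \col{3}.

Intermediate problems are easy to obtain under the ETH by padding a hard problem; see e.g.~\cite{Marx}.
In our setting neither the problem nor the graph class refers to the size of the instance.
A single finite graph has to enforce the padding, in every instance and by exactly the right amount.

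Let us sketch how this is done.
Having diameter 2 is a condition of the form ``every pair has a witness''.
In \cref{sec:encoding} we show that, with a suitable target, it can express any finite system of such conditions on a constraint satisfaction instance.
In \cref{sec:machines} we design conditions under which an instance with $k$ independent bits must contain $k-1$ steps of a run of a fixed counter machine.
A counter with value $r$ is stored as a combination of $r$ bits, and so many such combinations must be present that large counters make the instance large.
Thus the number of independent bits in an instance of size $n$ is governed by how long the machine can run on small counters.
In \cref{sec:proofs} we choose suitable machines.

Our algorithms start by testing whether the instance is 3-colorable, and the bound of~\cite{DPR} is too weak for this purpose.
So in \cref{sec:three} we first prove the following.

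\begin{theorem}\label{thm:three}
Let $G$ be an $n$-vertex diameter-2 graph, given with lists $L(v)\subseteq\{1,2,3\}$ and a cost for each vertex-color pair.
Using $2^{\Oh(\log^3 n)}$ operations, one can count the proper colorings of $G$ that respect $L$ and find one of minimum cost.
\end{theorem}

This also provides the weighted extension asked for in~\cite{DPR}, which includes \textsc{Independent Odd Cycle Transversal}.

\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$, and logarithms are binary.
Graphs are finite and simple.
In a \emph{diameter-2} graph, any two distinct nonadjacent vertices have a common neighbor.
We write $G\to H$ if there is a homomorphism from $G$ to $H$.
Hidden constants may depend on the target and on the objects from which it is built.

We use the ETH through its consequence that \sat\ with $m$ clauses cannot be solved in time $2^{o(m)}$~\cite{IPZ}.
We also need the following classic bound.

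\begin{theorem}[Sauer~\cite{Sauer}, Shelah~\cite{Shelah}]\label{thm:sauer}
If $\mathcal{X}\subseteq\{0,1\}^n$ and there are no $k+1$ coordinates on which $\mathcal{X}$ realizes all $2^{k+1}$ patterns, then $|\mathcal{X}|\leq (n+1)^k$.
\end{theorem}

\subparagraph*{Specifications.}
A \emph{specification} $\Sigma$ consists of finitely many objects of three kinds.
\begin{itemize}
\item \emph{Types.} Each type $\tau$ has a finite domain $D_\tau$. There is a distinguished type $X$ with $D_X=\{0,1\}$.
\item \emph{Relations.} Each position of a relation has a type, and the relation is a subset of the product of the corresponding domains.
\item \emph{Rules.} A rule on an ordered pair of types $(\alpha,\beta)$ is a nonempty set of relations whose first two positions have types $\alpha$ and $\beta$.
\end{itemize}
Relations are distinguished by their names, and each belongs to at most one rule.

An \emph{instance} of $\Sigma$ has typed variables, \emph{constraints} $R(v_1,v_2,\ldots)$ with matching types, and \emph{conflicts}.
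The variables of type $X$ are called \emph{bits}, and a conflict is a pair of (possibly equal) bits.
A \emph{solution} gives each variable a value from its domain, so that all constraints hold and no conflict has both bits equal to 1.
The \emph{size} of an instance is the total number of its variables, constraints, and conflicts.

An instance is \emph{saturated} if, for every rule $\mathcal{R}$ on $(\alpha,\beta)$ and all (possibly equal) variables $u$ of type $\alpha$ and $v$ of type $\beta$, it has a constraint $R(u,v,\ldots)$ with $R\in\mathcal{R}$.
We call $\Sigma$ \emph{tame} if its instances without conflicts, saturated or not, can be solved in polynomial time.

Saturation combines two restrictions studied before: a constraint on every pair, as in the full constraint satisfaction problems of Feder and Hell~\cite{FH}, and closure under operations, as in the work of Barto, DeMeo, and Mottet~\cite{BDM}.

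\section{Coloring with three colors}\label{sec:three}

In this section we prove \cref{thm:three}.
Fix an $n$-vertex diameter-2 graph $G$.

A partial map $\rho$ from $V(G)$ to $[3]$ \emph{forces} color $a$ on $v$ if $\rho(v)=a$ or, recursively, each of the two other colors is forced on some neighbor of $v$.
We call $\rho$ \emph{viable} if it does not force two colors on one vertex, nor the same color on adjacent vertices.
This can be tested in polynomial time.
Proper colorings are viable, and so are restrictions of viable maps.
A set $Z$ disjoint from the domain of $\rho$ is \emph{free for $\rho$} if all $3^{|Z|}$ extensions of $\rho$ to $Z$ are viable.

\begin{lemma}\label{lem:free}
Every free set has at most $2\log n+2$ vertices.
\end{lemma}
\begin{proof}
Every subset of a free set is free for the empty map.
So suppose that $2m+1$ distinct vertices, $z_0$ and $z_{j,b}$ for $j\in[m]$ and $b\in\{0,1\}$, form a set that is free for the empty map.
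It suffices to show that $n\geq 2^m$.
Let $Z_j$ consist of $z_0$ and all $z_{i,b}$ with $i\leq j$.
By induction on $j$ we define a vertex $v_s$ for each $s\in\{0,1\}^j$ so that the following holds.
\begin{description}
\item[($\star$)] For all $s,s'\in\{0,1\}^j$, some coloring of $Z_j$ forces colors on both $v_s$ and $v_{s'}$, and these colors differ if $s\neq s'$.
\end{description}
For $j=0$ we take $z_0$.
Let $j\geq 1$ and $s\in\{0,1\}^{j-1}$.
Some coloring of $Z_{j-1}$ forces a color on $v_s$, and it stays viable whichever color we give to $z_{j,b}$.
Hence $v_s$ and $z_{j,b}$ are distinct and nonadjacent.
Let $v_{sb}$ be a common neighbor of them.

To check ($\star$) for $sb$ and $s'b'$, take the coloring of $Z_{j-1}$ given for $s,s'$, and let $a,a'$ be the colors it forces on $v_s,v_{s'}$.
If $b=b'$, give $z_{j,b}$ a color outside $\{a,a'\}$.
This forces colors on $v_{sb}$ and $v_{s'b}$, which differ if $a\neq a'$.
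If $b\neq b'$, choose distinct colors $e\neq a$ and $e'\neq a'$.
Give $z_{j,b}$ the color outside $\{a,e\}$ and $z_{j,b'}$ the color outside $\{a',e'\}$.
This forces $e$ on $v_{sb}$ and $e'$ on $v_{s'b'}$.

By ($\star$) for $j=m$ and viability, the $2^m$ vertices $v_s$ are distinct.
\end{proof}

The next proof uses the number of free sets as a potential.
It adapts the argument by which Alon, Hanneke, Holzman, and Moran~\cite{AHHM} disambiguate partial concept classes.

\begin{lemma}\label{lem:split}
In time $2^{\Oh(\log^3 n)}$ one can compute a family of list assignments, with all lists of size at most 2, such that every proper 3-coloring of $G$ respects exactly one of them.
\end{lemma}
\begin{proof}
Let $\mu(\rho)$ be the number of sets that are free for $\rho$.
It is positive if $\rho$ is viable.
By \cref{lem:free}, it is at most $n^{\Oh(\log n)}$ and can be computed in time $n^{\Oh(\log n)}$.
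For an uncolored vertex $v$, let $\rho_a$ extend $\rho$ by giving $v$ the color $a$.
If $Z$ is free for some $\rho_a$, then it is free for $\rho$.
If it is free for all three, then $Z\cup\{v\}$ is free for $\rho$ too.
Therefore $\mu(\rho_1)+\mu(\rho_2)+\mu(\rho_3)\leq 2\mu(\rho)$, and so $\mu(\rho_a)\leq\frac23\mu(\rho)$ for some $a$.

Start with the empty map and process the vertices one by one.
At $v$, find such a color $a$ and branch.
In the first branch $v$ gets the list $\{a\}$ and $\rho$ is replaced by $\rho_a$; this branch is discarded if $\rho_a$ is not viable.
In the second, $v$ gets the list $[3]\setminus\{a\}$ and $\rho$ is unchanged.
Each proper coloring follows exactly one path to the end.
Each path has length at most $n$ and takes the first branch $\Oh(\log^2 n)$ times.
Thus the recursion tree has $n^{\Oh(\log^2 n)}$ nodes.
\end{proof}

For the decision problem we could now finish with 2-\textsc{Sat}~\cite{Edwards}.
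To handle counting and costs, we use the diameter once more.

\begin{proof}[Proof of \cref{thm:three}]
Intersect the input lists with each assignment from \cref{lem:split}.
It remains to solve, in polynomial time, an instance whose lists have size at most 2.
We exhaustively apply two rules, which preserve the set of colorings, and discard an instance once it has an empty list.
\begin{description}
\item[R1] If $L(v)=\{a\}$, delete $a$ from the lists of the neighbors of $v$.
\item[R2] If $a\in L(v)$, and setting $L(v):=\{a\}$ lets R1 produce an empty list, delete $a$ from $L(v)$.
\end{description}
Call a vertex \emph{open} if its list has size 2, and let $\psi$ be the number of pairs of open vertices with different lists.
While $\psi>0$, we branch on the color of any open vertex $x$.

We claim that every open vertex $y$ with $L(y)\neq L(x)$ stays open in at most one of the two branches.
Say $L(x)=\{2,3\}$ and $L(y)=\{1,3\}$.
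If $xy$ is an edge, the claim follows from R1.
Otherwise $x$ and $y$ have a common neighbor $z$.
Coloring $(x,y)$ with $(2,1)$, $(3,1)$, or $(2,3)$ leaves for $z$ only the color $3$, $2$, or $1$, respectively.
One of these colors is not in $L(z)$, so in the corresponding branch R2 shortens the list of $y$.

Every pair counted by $\psi$ contains a vertex whose list is not $L(x)$.
Hence the values of $\psi$ in the two branches sum to at most its current value.
So each level of the recursion tree has at most $n^2$ internal nodes, and the depth is at most $n$.

When $\psi=0$, all open vertices have the same list, and by R1 their other neighbors do not use its colors.
Each component of the graph induced by the open vertices then has zero or two colorings, chosen independently.
Counting and minimizing the cost are immediate.
\end{proof}

\section{Encoding specifications in diameter-2 graphs}\label{sec:encoding}

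In this section we prove the following transfer theorem.

\begin{theorem}\label{thm:transfer}
Given a tame specification $\Sigma$, one can construct a $K_4$-free, 4-colorable graph $H$ with the following properties.
\begin{enumerate}
\item If saturated instances of $\Sigma$ with at most $n$ variables can be solved in time $F(n)$, then \col{H} in $n$-vertex diameter-2 graphs can be solved in time $2^{\Oh(\log^3 n)}+n^{\Oh(1)}F(n)$.
\item Given a saturated instance $I$ of size $N$, one can construct in polynomial time a diameter-2 graph $G$ with $\Theta(N)$ vertices, such that $G\to H$ if and only if $I$ has a solution.
\end{enumerate}
\end{theorem}

The target has three layers.
\emph{Sorts} carry the variables and constraints.
\emph{Hubs} supply common neighbors to all pairs of sorts on which the diameter should impose nothing.
The \emph{frame} lets an algorithm recognize which vertex of an instance plays which role.

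\subsection{Building the target}

\subparagraph*{Sorts.}
We first define a graph $S$, whose vertices are the sorts.
Create a \emph{port} for every position of every relation, except that the relations of one rule share a port for their first positions, and another port for their second positions.
For each type $\tau$, form a tree $B_\tau$ by joining a new vertex $\tau$ to every port of type $\tau$ by a private path of length 2.
For each relation $R$, add a vertex $R$ adjacent to its ports.
The graph $S_0$ obtained so far is bipartite, with types and ports forming one side.

An \emph{obligation} is an ordered pair $(s,t)$ of adjacent vertices of $S_0$ in which $t$ is not a relation.
Let $(s_1,t_1),\ldots,(s_g,t_g)$ be all obligations, and let $\ell=2g+5$.
Add vertices $y_1,\ldots,y_\ell$ so that $X,y_1,\ldots,y_\ell$ is a cycle.
For each $j\in[g]$, add a \emph{trigger} $o_j$ adjacent to $t_j$, $y_{j+1}$, and $y_{j+4}$.
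This completes $S$.
The triggers are independent, each has an independent neighborhood, and the rest of $S$ is bipartite.
So $S$ is triangle-free and has a proper 3-coloring, which we fix.

The following pairs of sorts are \emph{critical}.
Each is nonadjacent, and we list all its common neighbors:
\begin{description}
\item[(C1)] the two shared ports of a rule, whose common neighbors are the relations of that rule;
\item[(C2)] $\{s_j,o_j\}$, whose only common neighbor is $t_j$;
\item[(C3)] $\{y_{j+1},y_{j+4}\}$, whose only common neighbor is $o_j$.
\end{description}

Each sort has a domain.
It is $D_\tau$ for the vertices of $B_\tau$, the set of tuples of $R$ for a relation $R$, the set $\{0,1\}$ for each $y_i$, and a singleton for a trigger.
Each edge of $S$ \emph{allows} certain pairs of values.
The edge $y_\ell X$ allows all pairs but $(1,1)$.
The other edges of the cycle and all edges of the trees are \emph{equality edges}, which allow exactly the pairs of equal values.
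The edge from $R$ to its $i$-th port allows each tuple together with its $i$-th entry.
Edges at triggers allow everything.

\subparagraph*{Hubs.}
Number the sorts $1,\ldots,\nu$.
We extend $S$ and its 3-coloring to a properly 3-colored graph $T$ by adding vertices called hubs.
\begin{enumerate}
\item For each noncritical pair of distinct sorts, add a hub adjacent to both, with a color that neither of them has.
\item Add hubs adjacent to one sort each, until the $i$-th sort has exactly $2\nu+i$ hub neighbors in one of the two colors available to them, and $2\nu-i$ in the other. This is possible, as the first step gave it fewer than $\nu$.
\item Add $5\nu$ hubs of each color that are adjacent to no sort.
\item Join every two hubs of different colors.
\end{enumerate}
Every sort has degree less than $5\nu$ in $T$, while every hub has at least $10\nu$ hub neighbors.
We also have the following property.
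\begin{description}
\item[(P)] The ends of an edge of $T$ have at most one sort as a common neighbor.
\end{description}
Indeed, $S$ is triangle-free, no hub is adjacent to three sorts, and no two hubs are adjacent to the same two sorts.

\subparagraph*{The frame.}
Obtain $\hT$ from $T$ by adding, for each $t\in V(T)$, two \emph{frame vertices} $t^+$ and $t^-$ adjacent to $t$, and all edges $t^+u^-$ with $t\neq u$.
No frame vertex lies in a triangle, so $\hT$ is $K_4$-free.
It is 4-colorable: give each $t^+$ color 4, and each $t^-$ a color in $[3]$ different from that of $t$.
The lists of common neighbors in (C1)--(C3) remain complete in $\hT$.

Finally, obtain $H$ from $\hT$ by replacing each sort with an independent set, one vertex for each value in its domain.
For adjacent sorts we join exactly the allowed pairs.
A hub or frame vertex adjacent to a sort is joined to all its values.
Thus $H\to\hT$, and a homomorphism $G\to H$ is the same as a homomorphism $\sigma\colon G\to\hT$ together with a \emph{valuation}.
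By this we mean a choice of a value for each vertex mapped to a sort, such that each edge mapped into $S$ receives an allowed pair.

\subsection{Recognizing the roles of vertices}

Let $G$ be a diameter-2 graph and let $\sigma\colon G\to\hT$ be a homomorphism.
Call a vertex of $\hT$ \emph{used} if it is in the image of $\sigma$.
Let $W$ be the set of used $t\in V(T)$ for which $t^+$ or $t^-$ is used, and let $U$ be the set of the other used vertices of $T$.
Part (a) below relies on edges that lie in no triangle; compare \cref{thm:piecyk}.

\begin{lemma}\label{lem:structure}
(a) If $\sigma(v)$ is a frame vertex, then $N_G(v)=\sigma^{-1}(N_{\hT}(\sigma(v)))$.

(b) If $G$ is not 3-colorable, then $U$ is independent, contains at most one sort, and is complete to $W$.
\end{lemma}
\begin{proof}
For (a), let $\sigma(u)$ be adjacent to $\sigma(v)$, so $u\neq v$.
A common neighbor of $u$ and $v$ would put $\sigma(v)$ in a triangle.
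Hence $uv$ is an edge.
The other inclusion is clear.

For (b), let $w\in W$ and $u\in U$.
Take a vertex of $G$ mapped to $w^+$ or $w^-$, and one mapped to $u$.
They are nonadjacent, so they have a common neighbor.
Its image is $w$, $u^+$, or $u^-$, and the last two are not used.
Thus $wu\in E(T)$, and $U$ is complete to $W$.

If $W=\emptyset$, then by connectivity the image of $\sigma$ lies in $T$ or in the frame, and both are 3-colorable.
Suppose that $W$ is nonempty and independent.
Then $U$ lies in a neighborhood in $T$, so it induces a bipartite graph.
Color $W$ with 1, $U$ with 2 and 3, the vertices $t^+$ with 2, and the vertices $t^-$ with 3.
This is a proper coloring of the image of $\sigma$.
Both cases contradict the assumption, so $W$ contains an edge.
All of $U$ is adjacent to both its ends.
Hence $U$ is monochromatic in the 3-coloring of $T$, and by (P) it contains at most one sort.
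\end{proof}

\begin{proof}[Proof of \cref{thm:transfer}(1)]
Let $G$ be a diameter-2 graph.
While two vertices have the same neighborhood, delete one of them; this preserves the answer and the bound on the diameter.
Test whether $G$ is 3-colorable using \cref{thm:three}.
If so, accept, since $H$ contains a triangle of hubs.
From now on assume that it is not.

\begin{claim}
In polynomial time one can list homomorphisms $G\to\hT$ such that $G\to H$ if and only if one of them has a valuation.
\end{claim}
\begin{claimproof}
Suppose that $\sigma$ has a valuation.
If $U$ contains a hub $h$, remap all of $\sigma^{-1}(U)$ to $h$.
By \cref{lem:structure}(b), the neighbors of these vertices are mapped to $W$, and $h$ is complete to $W$.
So the new map is again a homomorphism with a valuation.
If $U$ contains no hub, then it has at most one element.
Thus we may assume that $|U|\leq 1$.

By \cref{lem:structure}(a), vertices with the same image in the frame have the same neighborhood.
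Hence each frame vertex has at most one preimage.
We try all $n^{\Oh(1)}$ choices of these preimages and of $U$.
They determine $\sigma$: any other vertex is mapped to $t$ if it is adjacent to the preimage of $t^+$ or $t^-$, and to the element of $U$ if there is no such $t$.
We keep the choices that define a homomorphism.
\end{claimproof}

Fix a listed homomorphism $\sigma$.
We express its valuations as solutions of an instance $I_\sigma$.
On the vertices mapped to the trees $B_\tau$ or to $y_1,\ldots,y_\ell$, take the smallest equivalence relation that relates
\begin{itemize}
\item the ends of every edge mapped to an equality edge, and
\item any two vertices mapped to the same port that have a common neighbor mapped to a relation.
\end{itemize}
Every valuation is constant on each class.
A class that contains a vertex mapped into $B_\tau$ becomes a variable of type $\tau$; this $\tau$ is unique.
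The other classes are mapped into $\{y_1,\ldots,y_\ell\}$, and they can always be given the value 0.

Each vertex mapped to a relation $R$ yields a constraint with relation $R$.
Its $i$-th variable is the class of the neighbors mapped to the $i$-th port of $R$, or a fresh variable if there are none.
Each edge mapped to $y_\ell X$ with both ends in variables yields a conflict.
Then $\sigma$ has a valuation if and only if $I_\sigma$ has a solution.

A variable that contains a vertex mapped to $y_\ell$ contains vertices mapped to all of $y_1,\ldots,y_\ell$.
So if some $y_i$ is unused, then $I_\sigma$ has no conflicts, and we solve it in polynomial time by tameness.

Suppose that all $y_i$ are used.
Two vertices mapped onto a critical pair are distinct and nonadjacent, so they have a common neighbor.
By (C3), all triggers are used.
By (C2), for each obligation $(s_j,t_j)$, every vertex mapped to $s_j$ has a neighbor mapped to $t_j$.
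Thus no fresh variables were created, and every variable of type $\tau$ contains a vertex mapped to each port of type $\tau$.
Now consider a rule on $(\alpha,\beta)$ and variables $u,v$ of these types.
Take a vertex of $u$ mapped to the first shared port of the rule, and a vertex of $v$ mapped to the second.
By (C1), they have a common neighbor that yields a constraint $R(u,v,\ldots)$ with $R$ in the rule.
So $I_\sigma$ is saturated and has at most $n$ variables, and we solve it in time $F(n)$.
\end{proof}

\subsection{Turning instances into graphs}

\begin{proof}[Proof of \cref{thm:transfer}(2)]
We build $G$ together with a homomorphism $\sigma_0\colon G\to\hT$, and write $V_t=\sigma_0^{-1}(t)$.
For each variable of type $\tau$, take a copy of $B_\tau$.
For each constraint $R(v_1,v_2,\ldots)$, put in $V_R$ a vertex adjacent, for each $i$, to the $i$-th port of $R$ in the tree of $v_i$.
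For each conflict, connect the centers of the trees of its two bits through a new copy of the path $y_1,\ldots,y_\ell$.
Next, add one copy of each trigger and each hub.
Then add one copy of $t^+$ and of $t^-$ for each $t\in V(T)$ with $V_t\neq\emptyset$.
The copies of triggers, hubs, and frame vertices keep their names, and receive all edges consistent with $\sigma_0$.
Call the vertices of $\sigma_0^{-1}(V(T))$ \emph{inner}, and the others \emph{outer}.

\begin{claim}
The graph $G$ has diameter 2 and is not 3-colorable.
\end{claim}
\begin{claimproof}
Let $s,t$ be sorts, possibly equal.
Unless $\{s,t\}$ is critical, some hub is complete to $V_s\cup V_t$.
For a pair as in (C1), saturation gives the common neighbors.
For (C2), every vertex of $V_{s_j}$ has a neighbor in $V_{t_j}$, which is adjacent to $o_j$.
For (C3), we use $o_j$.
Every inner vertex has hub neighbors of two colors, so it is within distance 2 of every hub.
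The vertex $t^+$ is complete to $V_t$, and reaches $t^-$ through $V_t$.
For $u\neq t$, it is adjacent to $u^-$, reaches $V_u$ through $u^-$, and reaches $u^+$ through $h^-$ for any hub $h\notin\{t,u\}$.
The case of $t^-$ is symmetric.

Consider a proper 3-coloring of $G$ and the vertices $h^+,h^-$ for hubs $h$.
A color that appears with both signs appears only on $h^+$ and $h^-$ for a single $h$.
So after ignoring at most three hubs, the two signs use disjoint sets of colors, and one of them uses only one color.
The remaining hubs avoid this color, but they contain a triangle, a contradiction.
\end{claimproof}

By construction, $I$ has a solution if and only if $\sigma_0$ has a valuation.
It therefore suffices to show that every homomorphism $\sigma\colon G\to\hT$ agrees with $\sigma_0$ on $V_s$ for each sort $s$.
Define $W$ and $U$ for $\sigma$ as before, and call a vertex of $G$ a \emph{marker} if $\sigma$ maps it to the frame.

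Every inner vertex forms a triangle with two hubs, so all markers are outer.
Outer vertices have pairwise distinct neighborhoods, so $\sigma$ is injective on markers by \cref{lem:structure}(a).
Hence a vertex mapped to $T$ is adjacent to at most two markers.
By the same lemma, it is adjacent to at least one exactly when it is mapped to $W$.

Suppose that some inner vertex $v\in V_t$ is mapped to $U$.
Then $t^+$ and $t^-$ are not markers.
Every other outer vertex is adjacent to one of these two, so there are at most four markers.
Each marker is adjacent to at most one hub.
Thus all but at most four hubs are mapped to $U$.
Two of them are adjacent, which contradicts \cref{lem:structure}(b).

So for each $t\in V(T)$ with $V_t\neq\emptyset$, one of $t^+,t^-$ is a marker.
Let $\theta(t)$ be the unique neighbor in $T$ of its image.
By \cref{lem:structure}(a), $V_t$ is exactly the set of inner vertices mapped to $\theta(t)$.
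In particular, $\theta$ is injective, and it preserves the edges at hubs.
By comparing degrees, $\theta$ maps hubs to hubs.
Thus it is an automorphism of the complete tripartite graph on the hubs, it permutes the three color classes of that graph, and it maps sorts to sorts.

Let $s$ be the $i$-th sort, with $V_s\neq\emptyset$.
Every sort has $4\nu$ hub neighbors, so $\theta$ maps the hub neighbors of $s$ onto those of $\theta(s)$.
Hence the latter also split by color into parts of sizes $2\nu+i$ and $2\nu-i$.
This means that $\theta(s)=s$.
\end{proof}

\section{Simulating counter machines}\label{sec:machines}

From now on we work only with specifications.
Let $*$ be either $\vee$ or addition modulo 2, denoted by $\oplus$.
A \emph{$*$-specification} is a specification of the following form.
Every domain is a power of $\{0,1\}$, whose coordinates we call \emph{fields}.
There is a \emph{clause relation} $x*y*z=1$ on three bits, which belongs to no rule.
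Every other relation is defined by equations between fields, of the forms $a=0$, $a=b$, and $a=b*b'$.

For $*=\oplus$ all these equations are linear.
For $*=\vee$ they are conjunctions of clauses with at most one negated literal.
In both cases they can be solved in polynomial time, even with some values prescribed.
In particular, every $*$-specification is tame.

\subparagraph*{Encoding formulas.}
Let $\Phi$ be a formula with $m$ clauses of three literals each, and let $k=3m$.
The instance $I_\Phi$ has bits $x_1,\ldots,x_k$, one for each occurrence of a literal.
It has a clause constraint for each clause, and a conflict for every two complementary occurrences.
For either operation, $I_\Phi$ has a solution if and only if $\Phi$ is satisfiable.
Indeed, a solution selects consistent literals from all clauses.
Conversely, given a satisfying assignment, we select exactly one true occurrence in each clause.

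\subparagraph*{Dimension and traces.}
A \emph{relaxed solution} of an instance is an assignment that satisfies everything except possibly the clause constraints and the conflicts.
A \emph{diagonal} of size $k$ consists of bits $x_1,\ldots,x_k$ and relaxed solutions $\varphi_1,\ldots,\varphi_k$ such that $\varphi_i(x_j)=1$ if and only if $i=j$.
The \emph{dimension} of an instance is the largest size of a diagonal.

Given a diagonal, the \emph{trace} of a field of a variable is the set of $i\in[k]$ for which this field is 1 in $\varphi_i$.
Traces of bits are called \emph{bit traces}, and every singleton is one.
On traces, $\vee$ acts as union and $\oplus$ as symmetric difference.

\begin{lemma}\label{lem:solve}
An instance with $n$ variables and dimension $k$ can be solved in time $2^k n^{\Oh(1)}$ if $*=\oplus$, and in time $(n+1)^{k+\Oh(1)}$ if $*=\vee$.
\end{lemma}
\begin{proof}
Let $\mathcal{X}$ be the set of restrictions of relaxed solutions to the bits.
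We can test in polynomial time whether a partial assignment extends to a member of $\mathcal{X}$.
So backtracking lists $\mathcal{X}$ in time $|\mathcal{X}|\cdot n^{\Oh(1)}$.
Clause constraints and conflicts involve only bits, and we check them for each member.
If $*=\oplus$, then $\mathcal{X}$ is a vector space.
Its basis in reduced echelon form gives a diagonal, so $|\mathcal{X}|\leq 2^k$.
If $*=\vee$, we use \cref{thm:sauer}, as any set of bits on which $\mathcal{X}$ realizes all patterns gives a diagonal.
\end{proof}

\subparagraph*{Machines.}
A \emph{machine} $M$ has $c\geq1$ counters holding nonnegative integers, a finite set $Q$ of states with an initial state $q_0$, and a finite set of transitions $(q,\mathsf{op},q')$.
The operation $\mathsf{op}$ acts on one counter $i$ and is one of the following:
\begin{itemize}
\item $\mathsf{inc}_i$ adds 1;
\item $\mathsf{reset}_i$ sets the counter to 0;
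\item $\mathsf{test}_i$ changes nothing, and can be used only if the counter is 0;
\item $\mathsf{dec}_i$ subtracts 1 if the counter is positive, and leaves it at 0 otherwise.
\end{itemize}
The machine may be nondeterministic.
A \emph{run} starts in $q_0$ with all counters 0, and it is \emph{$r$-bounded} if no counter ever exceeds $r$.
Let $\len_M(r)$ be the supremum of the numbers of transitions in $r$-bounded runs.

We define a $*$-specification $\Sigma(M,*)$, where $*=\oplus$ is permitted only if $M$ does not use $\mathsf{dec}$.
Besides $X$, it has a type $C_q$ for each state $q$ and a type $P_e$ for each transition $e$.
A variable $u$ of one of these types has a \emph{head} field $u.h$ and \emph{counter} fields $u.a=(u.a_1,\ldots,u.a_c)$.
We write $u=(u.h;u.a)$.
The rules are as follows.
\begin{description}
\item[S1] A rule on $(X,X)$. Its only relation is on triples $(x,x',w)$ with $w$ of type $C_{q_0}$, and says that $w=(x;0,\ldots,0)$.
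\item[S2] A rule on $(C_q,C_{q'})$ for all states $q,q'$. It consists of:
\begin{itemize}
\item the relation $u.h=v.h$ on pairs $(u,v)$;
\item for each $e$ leaving $q$, the relation $w=(v.h;u.a)$ on triples $(u,v,w)$ with $w$ of type $P_e$;
\item for each $e$ leaving $q'$, the relation $w=(u.h;v.a)$ on triples $(u,v,w)$ with $w$ of type $P_e$.
\end{itemize}
\item[S3] A rule on $(P_e,X)$ for each $e=(q,\mathsf{op},q')$. Let $\mathsf{op}$ act on counter $i$. The relations are on triples $(u,x,w)$ with $w$ of type $C_{q'}$. They say that $w$ and $u$ agree on all fields other than $a_i$, and that:
\begin{itemize}
\item $w.a_i=u.a_i*x$, for $\mathsf{inc}_i$;
\item $w.a_i=0$, for $\mathsf{reset}_i$;
\item $w.a_i=u.a_i=0$, for $\mathsf{test}_i$.
\end{itemize}
For $\mathsf{dec}_i$ there are two relations. One says that $w.a_i=u.a_i$. The other has a fourth position $y$ of type $X$, and says that $u.a_i=w.a_i\vee y$.
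\end{description}

The point of S2 is that whenever two different heads meet, one of them has to take over the configuration of the other and advance it by a step.
If the larger head always does so, then $k$ heads need only $k-1$ steps.
The next lemma makes this precise, and \cref{lem:run} shows that fewer steps do not suffice.

\begin{lemma}\label{lem:instance}
Given a formula $\Phi$ with $k$ occurrences of literals and an integer $r\geq 1$ with $\len_M(r)\geq k-1$, one can construct in time $k^{\Oh(r)}$ a saturated instance of $\Sigma(M,*)$ that has a solution if and only if $\Phi$ is satisfiable.
\end{lemma}
\begin{proof}
By searching the graph of configurations, find an $r$-bounded run with transitions $e_1,\ldots,e_{k-1}$ and states $q_0,\ldots,q_{k-1}$.
Start with $I_\Phi$.
Consider all $0\leq t<j\leq k$ and all tuples $A=(A_1,\ldots,A_c)$ of subsets of $[k]$ in which $|A_i|$ is at most the value of counter $i$ after $t$ steps.
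For each such triple add a variable $C(j,t,A)$ of type $C_{q_t}$.
If $t+1<j$, also add a variable $P(j,t,A)$ of type $P_{e_{t+1}}$.
In the \emph{intended value} of either variable, the head is $x_j$, and the field $a_i$ is the result of combining all $x_l$ with $l\in A_i$ by $*$ (it is 0 if $A_i=\emptyset$).

We now add constraints that make the instance saturated.
For S1 and bits $x_j,x_{j'}$, use $w=C(j,0,(\emptyset,\ldots,\emptyset))$.

For S2, consider $u=C(j,t,A)$ and $v=C(j',t',A')$.
If $j=j'$, use the equality of heads.
If $j<j'$, use $w=P(j',t,A)$, which exists because $t+1\leq j<j'$.
The case $j>j'$ is symmetric.

For S3, consider $u=P(j,t,A)$ and a bit $x_l$, and let $e_{t+1}$ act on counter $i$.
Use $w=C(j,t+1,A')$, where $A'$ differs from $A$ at most in the $i$-th set.
For $\mathsf{inc}_i$, let $A'_i$ be the union or the symmetric difference of $A_i$ and $\{l\}$, according to $*$.
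For $\mathsf{reset}_i$ and $\mathsf{test}_i$, let $A'_i=\emptyset$; in the latter case $A_i$ is empty too.
For $\mathsf{dec}_i$ with $A_i=\emptyset$, let $A'_i=\emptyset$ and use the first relation.
For $\mathsf{dec}_i$ with $A_i\neq\emptyset$, remove some $l'$ from $A_i$ and use the second relation with $y=x_{l'}$.
In every case $A'$ obeys the size bounds for step $t+1$.

The instance has size $k^{\Oh(r)}$.
For any values of the bits, the intended values satisfy all new constraints.
So it has a solution if and only if $I_\Phi$ does.
\end{proof}

For the converse, call the trace of any counter field a \emph{counter trace}.
An arbitrary instance may have bit traces with many elements, so a single $\mathsf{dec}$ may remove many elements from a counter trace.
We therefore measure counter traces in units of some size $d$.

\begin{lemma}\label{lem:run}
Consider a saturated instance of $\Sigma(M,*)$ with a diagonal of size $k\geq 1$.
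Suppose that $Y\subseteq[k]$ and integers $d\geq 1$, $r\geq 0$ satisfy:
\begin{description}
\item[(i)] every counter trace $A\subseteq Y$ has at most $dr$ elements;
\item[(ii)] for every counter trace $A\subseteq Y$, the set $Y\setminus A$ contains a bit trace of size $d$;
\item[(iii)] if $M$ uses $\mathsf{dec}$, then every bit trace contained in $Y$ has at most $d$ elements.
\end{description}
Then $\len_M(r)\geq k-1$.
\end{lemma}
\begin{proof}
Call a variable $u$ of type $C_q$ \emph{$t$-good} if some $r$-bounded run of length $t$ ends in state $q$ with counter values $z_1,\ldots,z_c$ such that, for each $i$, the trace of $u.a_i$ is contained in $Y$ and has at least $dz_i$ elements.
Let $J_t$ be the set of $j\in[k]$ for which the head of some $t$-good variable has trace $\{j\}$.
By S1 we have $J_0=[k]$.

We claim that of any two distinct $j,j'\in J_t$, at least one is in $J_{t+1}$.
Then $|J_{t+1}|\geq|J_t|-1$, so $J_{k-1}\neq\emptyset$, which proves the lemma.

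Let $u$ and $v$ be $t$-good variables witnessing $j$ and $j'$, and apply S2 to them.
Their heads have different traces, so the constraint we get is not the equality of heads.
By symmetry we may assume that it provides a variable $u'$ of type $P_e$, where $e$ leaves the state of $u$, with head trace $\{j'\}$ and the same counter traces as $u$.
Let $e$ act on counter $i$, let $A$ be the trace of $u.a_i$, and let $z$ be the value of counter $i$ at the end of the run for $u$.
So $A\subseteq Y$ and $|A|\geq dz$.
By (ii) there is a bit $x$ whose trace has size $d$ and lies in $Y\setminus A$.
Apply S3 to $u'$ and $x$.
We get a variable $w$ with the same traces as $u'$, except that $A$ is replaced by some set $A'$.

We check that the run can be extended by $e$, and that the new value $z'$ of counter $i$ satisfies $|A'|\geq dz'$.
\begin{itemize}
\item For $\mathsf{inc}_i$, the set $A'$ is the disjoint union of $A$ and the trace of $x$, so $|A'|\geq d(z+1)$.
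\item For $\mathsf{reset}_i$, we have $A'=\emptyset$ and $z'=0$.
\item For $\mathsf{test}_i$, we have $A=A'=\emptyset$. Hence $z=0$ and the test is passed.
\item For $\mathsf{dec}_i$, either $A'=A$, or $A$ is the union of $A'$ and a bit trace. This bit trace lies in $Y$, so $|A'|\geq|A|-d$ by (iii). Hence $|A'|\geq d\max(z-1,0)$.
\end{itemize}
In every case $A'\subseteq Y$, so $z'\leq r$ by (i).
Thus $w$ is $(t+1)$-good and $j'\in J_{t+1}$.
\end{proof}

\section{Proving the main theorems}\label{sec:proofs}

\subsection{Tight running times}

\begin{proof}[Proof of \cref{thm:main}]
In both cases $H$ is obtained by applying \cref{thm:transfer} to a $\oplus$-specification, and $\log^3 n=\Oh(f(n))$.
For the upper bound, by \cref{lem:solve}, it suffices to show that saturated instances with at most $n$ variables have dimension $\Oh(f(n))$.
For the lower bound, it suffices to turn a formula with $m$ clauses, in time $2^{o(m)}$, into an equivalent diameter-2 graph whose number $n$ of vertices satisfies $f(n)=\Oh(m)$.

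\subparagraph*{Case 1: $f(n)=n^{1/c}$.}
Here no machine is needed.
Take types $X_1=X,X_2,\ldots,X_c$, each with one field.
For each $j<c$, take a rule on $(X_j,X)$ whose only relation is $w=u\oplus x$ on triples $(u,x,w)$, with $w$ of type $X_{j+1}$.
Consider a saturated instance with a diagonal of size $k$.
By induction on $j$, every $j$-element subset of $[k]$ is the trace of a variable of type $X_j$.
Hence $\binom{k}{c}\leq n$ and $k=\Oh(n^{1/c})$.

Given $\Phi$, we saturate $I_\Phi$ by adding a variable of type $X_j$ for each sequence of $j$ bits, where $2\leq j\leq c$.
It is constrained to be the sum of the variable for its prefix and its last bit.
As $c\geq 2$, the instance and the resulting graph have size $\Oh(m^c)$, as required.

\subparagraph*{Case 2: $f(n)=(\log n/\log\log n)^c$.}
We use $\Sigma(M,\oplus)$, where $M$ is an odometer with $c$ counters.
Its states are $1,\ldots,c$, with 1 initial.
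Its transitions are $(1,\mathsf{inc}_i,i)$ for $i\in[c]$, and $(i,\mathsf{reset}_{i-1},i-1)$ for $i\geq 2$.
Between consecutive visits to state 1 it increments one counter and resets all lower ones.
This takes at most $c$ steps, and increases the vector of counters, read from the highest, in the lexicographic order.
Moreover, $M$ can count through all $c$-digit numbers in base $r+1$.
Therefore
\[
(r+1)^c-1\leq\len_M(r)<c\,(r+1)^c.
\]

Consider a saturated instance with at most $n$ variables and a diagonal of size $k>c$.
Let $s=\lfloor((k-1)/c)^{1/c}\rfloor$, so that $\len_M(s-1)<k-1$.
Suppose that some $s$-element set $Y\subseteq[k]$ is not a counter trace.
Then every counter trace contained in $Y$ is a proper subset of it.
Since singletons are bit traces, \cref{lem:run} applies with $d=1$ and $r=s-1$, and gives a contradiction.
So all $s$-element sets are counter traces, and
\[
(k/s)^s\leq\binom{k}{s}\leq cn.
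\]
As $k=\Theta(s^c)$, we get $s\log s=\Oh(\log n)$.
Thus $s=\Oh(\log n/\log\log n)$ and $k=\Oh(f(n))$.

Given $\Phi$, apply \cref{lem:instance} with $k=3m$ and $r=\lceil k^{1/c}\rceil$, and then \cref{thm:transfer}(2).
This takes time $2^{\Oh(m^{1/c}\log m)}$ and gives an $n$-vertex graph with $\log n=\Oh(r\log r)$.
Hence $\log n/\log\log n=\Oh(r)$ and $f(n)=\Oh(m)$.
\end{proof}

\begin{proof}[Proof of \cref{cor:intermediate}]
Take the graph $H$ from Case 2 for some $c\geq 4$ with $1/c<\varepsilon$.
If the problem were polynomial-time solvable, the reduction above would solve \sat\ in time $2^{\Oh(m^{1/c}\log m)}$.
If it were \NP-hard, our algorithm would solve \sat\ in quasi-polynomial time.
Both contradict the assumption.
\end{proof}

\subsection{Undecidability}

We first determine the \NP-hard cases among the targets that come from machines.

\begin{proposition}\label{prop:machine}
Let $M$ be a machine and let $H$ be the graph given by \cref{thm:transfer} for $\Sigma(M,\vee)$.
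If $\len_M(r)=\infty$ for some $r$, then \col{H} in diameter-2 graphs is \NP-complete.
Otherwise it can be solved in quasi-polynomial time.
\end{proposition}
\begin{proof}
In the first case we apply \cref{lem:instance} with a constant $r$.
Together with \cref{thm:transfer}(2), this is a polynomial-time reduction from \sat.

In the second case no run repeats a configuration, so $\len_M(r)<|Q|(r+1)^c$ for all $r$.
By \cref{thm:transfer}(1) and \cref{lem:solve}, it suffices to bound the dimension $k$ of a saturated instance with $n$ variables by a polynomial in $\log n$.
Let $\lambda=\lceil\log(4cn)\rceil$, assume that $k>2\lambda^3$, and fix a diagonal of size $k$.

There are at most $cn$ bit traces and counter traces in total.
A uniformly random subset of $[k]$ contains one of size greater than $\lambda$ with probability at most $cn2^{-\lambda}\leq\frac14$.
It has at least $k/2$ elements with probability at least $\frac12$.
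So there is a set $Y$ with $|Y|>\lambda^3$ in which all bit traces and counter traces have size at most $\lambda$.

We shrink $Y$ in rounds.
Let $d$ be the largest size of a bit trace contained in $Y$.
If $Y$ contains $\lambda+1$ pairwise disjoint bit traces of size $d$, we stop.
Otherwise we delete from $Y$ the union of a maximal family of pairwise disjoint such traces.
This deletes at most $\lambda^2$ elements and decreases $d$.
Initially $d\leq\lambda$.
After at most $\lambda$ rounds $Y$ is still nonempty, so it contains a singleton trace and $d\geq1$.
Hence the process stops, with some $d\geq 1$.

The final $Y$ and $d$ satisfy the assumptions of \cref{lem:run} with $r=\lambda$.
Conditions (i) and (iii) are immediate.
For (ii), a counter trace in $Y$ has at most $\lambda$ elements, so it misses one of the $\lambda+1$ disjoint traces.
We conclude that $k\leq\len_M(\lambda)+1\leq|Q|(\lambda+1)^c$.
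\end{proof}

A \emph{Minsky machine} is a deterministic program with two counters $b_1,b_2$ and a halting state.
Each other state has an instruction ``increment $b_i$ and go to $q$'' or ``if $b_i=0$, go to $q$; otherwise decrement $b_i$ and go to $q'$''.
It is undecidable whether such a program halts when started with both counters 0~\cite{Minsky}.

Our machines cannot check that a counter is positive.
We compensate by keeping track of the sum of all counters, following the idea used by Mayr~\cite{Mayr} for lossy counter machines.

\begin{proof}[Proof of \cref{thm:undecidable}]
By \cref{prop:machine}, it suffices to construct a machine $M$ such that $\len_M(r)=\infty$ for some $r$ if and only if $Z$ halts.
We may assume that $Z$ does not start in its halting state.
The counters of $M$ are $b_1$, $b_2$, a \emph{clock}, and a \emph{reserve}.
A \emph{move} from one counter to another is a $\mathsf{dec}$ on the first followed by an $\mathsf{inc}$ on the second, through a private intermediate state.
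It is \emph{faulty} if the first counter was 0.
A faulty move increases the sum of the counters by one, and any other move preserves it.

The machine $M$ starts in the initial state of $Z$ and simulates it.
Each simulated instruction begins with a move from the reserve to the clock.
An increment of $b_i$ then becomes a move from the reserve to $b_i$.
For a conditional instruction, $M$ either applies $\mathsf{test}$ to $b_i$ and goes to $q$, or moves from $b_i$ to the reserve and goes to $q'$.
In the halting state, $M$ may make any number of moves from $b_1$, $b_2$, and the clock to the reserve.
It may then \emph{restart}: apply $\mathsf{test}$ to $b_1$ and $b_2$ and return to the initial state.

Suppose that $Z$ halts after $s$ steps.
Then $M$ can forever repeat the following: follow the computation of $Z$, empty the other counters into the reserve, and restart.
In this run only moves from the reserve can be faulty.
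Right after such a move the reserve is 0, so the sum of the counters is at most $2s$.
Since no other move increases the sum, $\len_M(2s)=\infty$.

Conversely, suppose that $\len_M(r)=\infty$.
Then the graph of configurations of $M$ has a directed cycle.
No move decreases the sum of the counters, so no move on the cycle is faulty.
The cycle contains a restart.
Otherwise it would consist only of simulated instructions, which increase the clock, or only of moves in the halting state, which increase the reserve.
After the restart, $M$ is in the initial configuration of $Z$, and without faulty moves it follows the computation of $Z$ exactly.
The cycle returns to the halting state, so $Z$ halts.
\end{proof}

\section{Possible extensions}

We finish with three questions that our arguments do not answer.

\subparagraph*{Other running times.}
The condition $c\geq 4$ in \cref{thm:main} is needed only to absorb the call to \cref{thm:three}, which we have not shown to be optimal.
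With a polynomial-time test of 3-colorability in its place, the proof works for every $c\geq2$.
At the other end, each of our targets is \NP-complete or has a quasi-polynomial algorithm.
Feder and Hell~\cite{FH} proved such a weak dichotomy for full constraint satisfaction problems with lists.
Does it hold for \col{H} in diameter-2 graphs, or can a running time such as $2^{2^{\sqrt{\log n}}}$ be optimal?

\subparagraph*{List homomorphisms.}
The algorithm in \cref{thm:transfer} accepts every 3-colorable graph at once, which is no longer correct in the presence of lists.
Are there \NP-intermediate cases of \textsc{List} \col{H} in diameter-2 graphs?

\subparagraph*{Restricted targets.}
\cref{thm:undecidable} leaves room for classifications within particular families of targets.
Natural candidates are the graphs without a 4-cycle and the circular cliques between $K_3$ and $K_4$.
For which of them is the problem \NP-hard?

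\end{document}
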